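\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\DeclareMathOperator{\Card}{Card}

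\title{The digit exchanges in the beta expansions\\ of linearly independent algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $\beta$ be a Pisot or Salem number, or a negative or complex analogue of one. Suppose that $1,\xi_1,\ldots,\xi_m$ are algebraic numbers, linearly independent over $\Q(\beta)$, and that $\xi_j$ has at most $N^{\theta_j+o(1)}$ digit exchanges among its first $N$ digits in base $\beta$. We prove that $\sum_j(1/\theta_j-1)\le r/2$, where $r$ is the additive rank of the differences of the conjugates of $(\xi_1,\ldots,\xi_m)$.

Consequently, in a number field of any degree greater than $1$ over $\Q(\beta)$, every element outside a proper subspace has $N^{2/3-o(1)}$ digit exchanges for infinitely many $N$. For an arbitrary number of degree $D\ge2$ we obtain the exponents $2/(D+1)$ and $(2+o(1))(\log D)/D$ in place of the classical $1/D$. The results apply to negative and rotational beta expansions.
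\end{abstract}

\section{Introduction}
Borel \cite{Bo} expected the digits of an algebraic irrational number in an integer base to behave like random ones. The same is expected of the aperiodic expansions of algebraic numbers in the real bases of R\'enyi \cite{Re}, when the base is algebraic. In particular, a positive proportion of the digits should be nonzero, and a positive proportion should differ from the next digit. This article gives lower bounds for these two quantities.

We first fix notation. Following Kaneko and Kawashima \cite{KK}, an algebraic integer $\beta\in\C$ with $|\beta|>1$ is a \emph{quasi-Pisot or quasi-Salem number} if all its conjugates other than $\beta$ and $\overline\beta$ lie in the closed unit disc. Integers $b\ge2$, Pisot numbers and Salem numbers are of this kind. Throughout, $\beta$ is such a number, $F=\Q(\beta)$, and $F_\infty\in\{\R,\C\}$ is the closure of $F$. For a place $v$ of a number field $F'$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $d_v=[F'_v:\Q_v]/[F':\Q]$. Note that $F$ has exactly one place $v_0$ with $|\beta|_{v_0}>1$.

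Consider an expansion
\begin{equation}\label{expansion}
\xi=\sum_{n\ge 1-R}t_n\beta^{-n}
\end{equation}
whose digits $\mathbf t=(t_n)$ lie in a finite subset of $F$. We count its nonzero digits and its digit exchanges by
\[
\nu(\mathbf t;N)=\Card\{1\le n\le N\mid t_n\ne0\},\qquad
\gamma(\mathbf t;N)=\Card\{1\le n\le N\mid t_n\ne t_{n+1}\}.
\]
Since $\gamma\le2\nu+1$, a lower bound for $\gamma$ is the stronger statement.

For the binary expansion of an algebraic number of degree $D\ge2$, Bailey, Borwein, Crandall and Pomerance \cite{BBCP} proved $\nu\gg N^{1/D}$. Along a sequence of $N$, the exponent $1/D$ already occurs in work of Erd\H os and Straus \cite{Er}; see \cite{KOT} for a recent survey. Kaneko extended the bound to other bases.

\begin{theorem}[{\cite[Theorem 2.2]{Ka}}]\label{known}
Let $\beta$ be a Pisot or Salem number, and let $(t_n)$ be a bounded sequence of nonnegative integers, not eventually zero. If $\sum t_n\beta^{-n}$ has degree $D$ over $F$, then $\nu(\mathbf t;N)\gg(N/\log N)^{1/D}$ for all large $N$.
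\end{theorem}

Later refinements have kept the exponent. Vandehey \cite{Va} improved the constant in front of $N^{1/2}$ for $\sqrt2$, and Ghidelli \cite{Gh} showed that $\sum b^{-n^k}$ does not have degree at most $k$ when $k=3,4$. For digit exchanges, Bugeaud and Evertse \cite{BE} and Bugeaud \cite{Bu} obtained the bound $(\log N)^{3/2}(\log\log N)^{-1/2}$. Kaneko and Kawashima \cite{KK} conjectured that Theorem \ref{known} has a counterpart for $\gamma$, and proved one under a divisibility condition on the minimal polynomial of $\xi$.

The proofs of the power bounds look for gaps in the sumsets of the set of nonzero positions, and so they stop at $1/D$. We pass this exponent by another method, for infinitely many $N$, with no condition on the signs of the digits or on the minimal polynomial. Our main theorem is an inequality for several numbers at once. It yields the exponent $2/3$, independent of the degree, for almost all elements of a number field.

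The proof uses an interpolation determinant in the sense of Laurent \cite{La}. As in the method of Roth and Ridout \cite{Ri}, each approximation has its own weighted variable. Determinants on weighted simplices of large dimension also appear in \cite{OAI}. We take the interpolation points in the additive group generated by the conjugates, with multiplicities that are almost invariant under translation, in the manner of a F\o lner set. The determinant is then small at all the conjugate embeddings together. The proof of the main theorem quotes two results: Roth's theorem over number fields and Philippon's zero estimate.

Section 2 contains the statements, Section 3 the applications to particular numeration systems, and Section 4 the proofs.

\section{Main results}
We call $\xi=\sum_{n\ge0}a_n\beta^{-n}$ a \emph{tempered representation} if $a_n\in F$ and, for some positive integer $C$ and all $n$, the number $Ca_n$ is an algebraic integer and all conjugates of $a_n$ have modulus at most $(n+2)^C$. Every $\xi\in F_\infty$ has one. Put $\lambda(\mathbf a;N)=\Card\{n\le N\mid a_n\neq0\}$ and
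\[
\theta(\xi)=\inf_{\mathbf a}\ \limsup_{N\to\infty}\frac{\log(1+\lambda(\mathbf a;N))}{\log N}\in[0,1],
\]
where $\mathbf a$ runs over the tempered representations of $\xi$. Adding and multiplying series gives
\begin{equation}\label{rules}
\theta(\xi+\xi')\le\max\{\theta(\xi),\theta(\xi')\},\qquad
\theta(\xi\xi')\le\theta(\xi)+\theta(\xi'),\qquad \theta|_F=0 .
\end{equation}
For an expansion (\ref{expansion}), the number $(\beta-1)\xi$ differs from $\sum_{n\ge1}(t_{n+1}-t_n)\beta^{-n}$ by an element of $F$. Hence, whenever $0<\vartheta<\theta(\xi)$,
\begin{equation}\label{transfer}
\gamma(\mathbf t;N)\ge N^{\vartheta}\quad\text{and}\quad\nu(\mathbf t;N)\ge N^{\vartheta}\qquad\text{for infinitely many }N.
\end{equation}

For a vector $\bxi=(\xi_1,\ldots,\xi_m)$ of algebraic numbers, let $r(\bxi)$ be the dimension of the $\Q$-vector space spanned by the vectors $\sigma\bxi-\bxi$ with $\sigma\in\mathrm{Gal}(\overline\Q/F)$. We have $r(\bxi)\le[F(\bxi):F]-1$.

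\begin{theorem}\label{main}
Let $\xi_1,\ldots,\xi_m\in F_\infty$ be algebraic numbers such that $1,\xi_1,\ldots,\xi_m$ are linearly independent over $F$. Then every $\theta(\xi_j)$ is positive, and
\[
\sum_{j=1}^m\left(\frac1{\theta(\xi_j)}-1\right)\le\frac{r(\bxi)}2 .
\]
\end{theorem}

\begin{corollary}\label{field}
Let $F_1\subset F_\infty$ be an extension of $F$ of finite degree $D\ge2$.
\begin{itemize}
\item[\rm(i)] For $0<\vartheta<1$, the set $\{\xi\in F_1\mid\theta(\xi)\le\vartheta\}$ is an $F$-vector space of dimension at most $1+\vartheta(D-1)/(2-2\vartheta)$.
\item[\rm(ii)] We have $\theta(\xi)\ge2/3$ for all $\xi\in F_1$ outside a proper $F$-subspace.
\item[\rm(iii)] If $F_1=F(\xi)$ and no quotient of two distinct conjugates of $\xi$ over $F$ is a root of unity, then $\theta(\xi^n)\ge2/3$ for all large $n$.
\end{itemize}
\end{corollary}
\begin{proof}
By (\ref{rules}), the conditions $\theta\le\vartheta$ and $\theta<2/3$ define subspaces containing $1$. For (i) and (ii), apply Theorem \ref{main} to a basis that contains $1$. A nonzero linear form on $F_1$ maps $(\xi^n)$ to a nonzero nondegenerate linear recurrence, so (iii) follows from (ii) and the Skolem--Mahler--Lech theorem.
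\end{proof}

\begin{corollary}\label{single}
Let $\xi\in F_\infty$ have degree $D\ge2$ over $F$. Then $\theta(\xi)\ge2/(r(\xi)+2)$, and
\[
\theta(\xi)\ge\Theta(D):=\max_{1\le m\le D-1}\frac{2}{D-1+2m}\sum_{j=1}^m\frac1j .
\]
We have $\Theta(D)\ge2/(D+1)>1/D$, and $\Theta(D)\ge(2+o(1))(\log D)/D$ as $D\to\infty$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to $(\xi,\xi^2,\ldots,\xi^m)$ and use $\theta(\xi^j)\le j\theta(\xi)$. The last two bounds come from $m=1$ and $m=\lfloor D/\log D\rfloor$.
\end{proof}

For $D=2,3,4,5,6$, the values of $\Theta(D)$ are $2/3$, $1/2$, $3/7$, $3/8$, $1/3$.

\begin{example}
For every $\varepsilon>0$ there are infinitely many $N$ such that the first $N$ binary digits of $\sqrt2$ contain at least $N^{2/3-\varepsilon}$ ones. More generally, let $p_1,\ldots,p_l$ be distinct primes and let $\beta$ be an integer. Then $\xi=\sqrt{p_1}+\cdots+\sqrt{p_l}$ has $r(\xi)=l$, so $\theta(\xi)\ge2/(l+2)$. The exponent of Theorem \ref{known} is $2^{-l}$ here.
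\end{example}

\begin{example}
Let $k\ge2$ be an integer and $\xi=\sum_{n\ge1}c_n\beta^{-n^k}$, with $c_n$ in a finite subset of $F\setminus\{0\}$. Then $\theta(\xi)\le1/k$. Also $\xi\notin F$, since otherwise the product formula would force all late tails of the series to vanish. Suppose that $\xi$ has finite degree $D$ over $F$. Corollary \ref{single} with $m=1$ gives $D\ge2k-1$. We may therefore take $m=k$, and get
\[
D\ge1+2k\left(\frac12+\frac13+\cdots+\frac1k\right).
\]
Thus $D\ge6$ for $k=3$ and $D\ge10$ for $k=4$.
\end{example}

\begin{remark}
Unlike Theorem \ref{known}, our bounds are proved only for infinitely many $N$, and they are not effective. So we do not prove the conjecture of \cite{KK} for all large $N$. For a prescribed number our exponent still decreases with the degree, and the transcendence of $\sum2^{-n^3}$ does not follow.
\end{remark}

We shall deduce Theorem \ref{main} from a variant with a condition on subspaces. Let $\kappa_1,\ldots,\kappa_m>0$. For a $\Q$-subspace $V$ of $\overline\Q^m$, with $\overline\Q$-span $\overline V$, put
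\[
\kappa(V)=\max_J\sum_{j\in J}\kappa_j,
\]
where $J$ runs over the sets of coordinate functions that are linearly independent on $\overline V$.

\begin{theorem}\label{key}
Let $\bxi$ be as in Theorem \ref{main}, and let $\Gamma$ be the additive group generated by the conjugates of $\bxi$ over $F$. Assume that
\begin{equation}\label{stable}
\kappa(V)>\tfrac12\dim_\Q V\quad\text{for every nonzero subspace $V$ of }\Q\Gamma .
\end{equation}
Then $\theta(\xi_j)\ge1/(1+\kappa_j)$ for at least one $j$.
\end{theorem}

\section{Application to negative and rotational beta expansion}
By (\ref{transfer}), our results hold for every algorithm whose digits lie in a finite subset of $F$. In this section $\varepsilon>0$ is arbitrary.

Let $\beta$ be a Pisot or Salem number. The $\beta$-expansion and the $(-\beta)$-expansion of Ito and Sadahiro \cite{IS} both have bounded integer digits, and $-\beta$ is a quasi-Pisot or quasi-Salem number. So in either expansion a real number of degree $D\ge2$ over $F$ satisfies
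\begin{equation}\label{application}
\gamma(\mathbf t;N)\ge N^{\Theta(D)-\varepsilon}\quad\text{for infinitely many }N.
\end{equation}

\begin{example}
Let $\beta=(1+\sqrt5)/2$. In the bases $\beta$ and $-\beta$, the exponent in (\ref{application}) is $2/3-\varepsilon$ for $\sqrt2$ and $1/2-\varepsilon$ for $\sqrt[3]2$.
\end{example}

Now let $\beta\notin\R$, and let $\tau_1,\tau_2\in F$ be linearly independent over $\R$. The rotational beta expansion of Akiyama and Caalim \cite{AC} is obtained by repeatedly multiplying by $\beta$ and reducing to a fixed fundamental parallelogram of $\Z\tau_1+\Z\tau_2$. Its digits form a finite subset of this lattice. Hence (\ref{application}) holds for every complex number of degree $D\ge2$ over $F$, and Corollary \ref{field} applies as well. The same is true of Surer's zeta-expansion \cite{Su}, whose digits are rational integers.

\begin{example}
For any nonreal $\beta$ we may take $\tau_1=1$ and $\tau_2=\beta$. The digits need not lie in an imaginary quadratic field, as was required in \cite{KK}. For every prime $p$ with $\sqrt p\notin F$, the expansion of $\sqrt p$ has at least $N^{2/3-\varepsilon}$ digit exchanges for infinitely many $N$.
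\end{example}

\section{Proof of main results}
\subsection{Reduction of Theorem \ref{main} to Theorem \ref{key}}
Suppose that Theorem \ref{main} fails. Discarding the $\xi_j$ with $\theta(\xi_j)=1$ does not increase $r(\bxi)$. We then find $\kappa_j>0$ with
\begin{equation}\label{excess}
(1+\kappa_j)\theta(\xi_j)<1\quad(1\le j\le m),\qquad \sum_j\kappa_j>r(\bxi)/2 .
\end{equation}
Among all systems that satisfy (\ref{excess}) and the hypothesis of Theorem \ref{main}, choose one with $m$ minimal, and order it so that $\kappa_1\ge\cdots\ge\kappa_m$. Subtract from $\bxi$ the mean of its conjugates. Then $\Gamma$ has rank $r(\bxi)$. It suffices to prove (\ref{stable}), for then Theorem \ref{key} contradicts (\ref{excess}).

The maximum defining $\kappa(V)$ is attained by choosing the coordinates greedily in the order $1,\ldots,m$. Thus $\kappa(V)=\int_0^\infty\dim\mathrm{pr}_y(\overline V)\,dy$, where $\mathrm{pr}_y$ is the projection to the coordinates with $\kappa_j>y$. It follows that $\varphi(V)=\frac12\dim_\Q V-\kappa(V)$ satisfies
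\[
\varphi(V+V')+\varphi(V\cap V')\ge\varphi(V)+\varphi(V').
\]
So there is a unique largest subspace $V$ of $\Q\Gamma$ at which $\varphi$ is maximal, and it is stable under $\mathrm{Gal}(\overline\Q/F)$. If (\ref{stable}) fails, then $V\ne0$ and $\varphi(V)\ge0$.

Let $J\neq\emptyset$ be the greedy set for $V$. For $j\notin J$, the coordinates satisfy a unique relation $z_j=\sum_{i\in J,\,i<j}c_{ji}z_i$ on $\overline V$, and $c_{ji}\in F$ by Galois invariance. Put $\xi_j'=\xi_j-\sum_ic_{ji}\xi_i$ for $j\notin J$. These numbers and $1$ are linearly independent over $F$, and $(1+\kappa_j)\theta(\xi'_j)<1$ by (\ref{rules}). The $F$-linear map that sends $\bxi$ to $\bxi'$ kills $V$, so
\[
\sum_{j\notin J}\kappa_j=\sum_j\kappa_j-\kappa(V)>\frac{r(\bxi)-\dim_\Q V}2\ge\frac{r(\bxi')}2 .
\]
In particular $\bxi'$ is not empty. This contradicts the minimality of $m$.

\subsection{Preliminaries for the proof of Theorem \ref{key}}
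From now on we assume (\ref{stable}) and $(1+\kappa_j)\theta(\xi_j)<1$ for all $j$, and we seek a contradiction. Let $r$ be the rank of $\Gamma$, and let $\kappa_1$ be the largest $\kappa_j$. Fix a small $\eta\in(0,1/4)$ and tempered representations $\xi_j=\sum_na_{j,n}\beta^{-n}$ such that
\begin{equation}\label{sparse}
\lambda(\mathbf a_j;N)\le N^{(1-\eta)/(1+\kappa_j)}\quad\text{for all large }N,
\end{equation}
and such that, for all $J\subset\{1,\ldots,m\}$ and all integers $0\le r'\le r$,
\begin{equation}\label{eta}
\sum_{j\in J}\kappa_j>\frac{r'}2\quad\Longrightarrow\quad\sum_{j\in J}(\kappa_j-2\eta)>r'\Big(\frac12+2\eta\Big).
\end{equation}
In particular $\kappa_j>2\eta$. The constants implied by $O$, $\ll$ and $\asymp$ depend only on the data fixed so far.

Here is the plan. The digits give a point $x$ with about $K$ coordinates, close to a point $p_{\bxi}$ of a lattice $\{p_c\mid c\in\Gamma\}$. We take a nonzero minor of the matrix of Taylor coefficients at the points $p_c\pm x$. It is small where $|\beta|_v>1$, because there the two families of points nearly coincide. It may be large where $|\beta|_v<1$. The two effects cancel to first order, and the terms of second order contradict the product formula.

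We first select many approximations to $\xi_1$ of comparable quality.

\begin{lemma}\label{approx}
There are arbitrarily large integers $K$ with the following property. Put $\delta=1/(16K)$. There exist $N\ge K^{1+2\eta}$, real numbers $N=b_0<b_1<\cdots<b_g=2N$, a set $I\subset\{1,\ldots,g\}$ of cardinality $G\gg K/(\log K)^2$, elements $y_1,\ldots,y_g\in F$, and a place $v_1$ with $|\beta|_{v_1}<1$, such that:
\begin{itemize}
\item[\rm(i)] The numbers $\delta_i=\log(b_i/b_{i-1})$ lie in $[4\delta/5,\delta]$, and $\sum_i(\delta-\delta_i)^2\le(G+1)\delta^2/4$.
\item[\rm(ii)] For $i\in I$, the number $y_i$ is a partial sum, of index at most $2N$, of the series for $\xi_1$, and $|\xi_1-y_i|\le|\beta|^{-b_i\ee^\delta}$. For $i\notin I$, we have $y_i=\beta^{-\lfloor b_i\rfloor}$.
\item[\rm(iii)] For all $i$, we have $|y_i|_v\le|\beta|_v^{-b_i}$ whenever $|\beta|_v<1$, and $|y_i|_{v_1}\ge|\beta|_{v_1}^{1-b_i}$.
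\end{itemize}
\end{lemma}
\begin{proof}
Let $N$ be large, and let $\cX$ be the set of values of the partial sums of the series for $\xi_1$ with index $n\in[5N/4,7N/4]$. Then $|\cX|\ll N^{(1-\eta)/(1+\kappa_1)}$. Let $\mathcal A$ be the finite nonempty set of places of $F$ with $|\beta|_v<1$. For $y\in\cX$ put
\[
p(y)=\max_{v\in\mathcal A}\frac{\log|y|_v}{-\log|\beta|_v},\qquad q(y)=-\frac{\log|\xi_1-y|}{\log|\beta|}.
\]
If $y$ is the $n$th partial sum, then $p(y)-O(\log N)\le n\le q(y)+O(\log N)$. Counting the indices $n$ gives
\begin{equation}\label{cover}
\sum_{y\in\cX}(q(y)-p(y))\ge N/3 .
\end{equation}

Roth's theorem over number fields \cite[Section 6.2]{BG} says that, for $\varepsilon>0$, all but finitely many $y\in F$ satisfy
\[
\min\{1,|\xi_1-y|\}^{d_{v_0}}\prod_{v\in\mathcal A}\max\{1,|y|_v\}^{-d_v}\ge\prod_v\max\{1,|y|_v\}^{-(2+\varepsilon)d_v}.
\]
For $y\in\cX$, the places outside $\mathcal A$ contribute $N^{O(1)}$ to the height. By the product formula for $\beta$, we get $q(y)\le(1+\varepsilon)\max\{p(y),0\}+O(\log N)$ for large $N$. Hence $q(y)-p(y)=o(N)$ uniformly on $\cX$, and $p(y)\in[9N/8,15N/8]$.

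The terms of (\ref{cover}) that are at least $N/(12|\cX|)$ have sum at least $N/4$. Sort them into the intervals $[2^{-j}N,2^{1-j}N)$. For some $j$, the corresponding terms have sum at least $N/(8j^2)$. Put $K=2^j$. Then $K\to\infty$ with $N$, and $K\le24|\cX|$, so $N\ge K^{1+2\eta}$. There are $\gg K/(\log K)^2$ elements $y$ with $q(y)-p(y)\ge N/K$. Keep $G\gg K/(\log K)^2$ of them for which $p(y)$ is attained at one and the same place $v_1$.

For two such elements $y\ne y'$, the product formula for $y-y'$ gives
\[
\min\{q(y),q(y')\}\le\max\{p(y),p(y')\}+O(\log N),
\]
and so $|p(y)-p(y')|\ge N/(2K)$. The points $\log p(y)$ therefore cut $[\log N,\log2N]$ into $G+1$ intervals, each of length at least $4\delta$. Divide an interval of length $l$ into $n=\lceil l/\delta\rceil\ge4$ equal parts. Its contribution to the sum in (i) is $(n\delta-l)^2/n\le\delta^2/4$. Let $\log b_0,\ldots,\log b_g$ be all the endpoints obtained. When $b_i=p(y)$ for a retained $y$, put $i\in I$ and $y_i=y$. Otherwise put $y_i=\beta^{-\lfloor b_i\rfloor}$. Since $q(y)\ge p(y)(1+1/(2K))$, all the assertions follow.
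\end{proof}

Fix a large $K$ as in Lemma \ref{approx}, and put
\[
n_0=K^{1+2\eta},\qquad w_j=K^{1+\kappa_j},\qquad L=K^{1/2+\eta}.
\]
Identify $\Gamma$ with $\Z^r$ through a basis $\gamma_1,\ldots,\gamma_r$ independent of $K$, and let $\|\cdot\|$ be the Euclidean norm on $\Z^r$. Let $S$ and $S^+$ be the sets of $c\in\Gamma$ with $\|c\|\le L\log K$ and $\|c\|\le2L\log K$, respectively. Let $F'$ be the Galois closure of $F(\bxi)$ over $F$, and extend $v_1$ to $F'$. We write $t=(t_1,\ldots,t_m)$ for $m$ variables, and $w\cdot k=\sum w_jk_j$ and $|k|=\sum k_j$ for $k\in\Z_{\ge0}^m$. The symbol $\partial^k$ denotes the derivative divided by $k!$.

\begin{lemma}\label{interpolation}
Put $E=\lfloor w_1/n_0\rfloor$. For each $j$ there is a polynomial $Q_j\in F'[t]$ with $\deg(Q_j-t_j^E)<E$ and $\partial^kQ_j(c)=0$ whenever $c\in S$ and $w\cdot k<w_1$.
\end{lemma}
\begin{proof}
We use the following case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}. Let $\mathbf G=\mathbb G_a^m\times\mathbb G_m^r\subset(\mathbb P^1)^{m+r}$, and let $W$ be a subspace of its Lie algebra. Suppose that a nonzero polynomial, of degree at most $D_l\ge1$ in the $l$th variable, vanishes at the identity to order at least $(m+r)T+1$ along $W$. Then some connected algebraic subgroup $\mathbf G'\ne\mathbf G$ satisfies
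\[
T^{\dim W-\dim(W\cap\operatorname{Lie}\mathbf G')}\,\mathcal H(\mathbf G';D_1,\ldots,D_{m+r})\ll D_1\cdots D_{m+r}.
\]
Here $\mathcal H$ is the leading form of the multiprojective Hilbert polynomial. It is $\gg\prod_{l\in J}D_l$ whenever $\mathbf G'$ projects with finite kernel onto the product of the factors indexed by $J$.

It suffices to show that the functionals $P\mapsto\partial^kP(c)$ in the statement are linearly independent on the polynomials of degree less than $E$. Suppose not. Applying a linear relation to $\ee^{t\cdot z}$, we obtain a nontrivial sum $\sum A_{c,k}z^k\ee^{c\cdot z}$ that vanishes to order at least $E$ at $z=0$. So the zero estimate applies with
\[
W=\{(z,\gamma_1\cdot z,\ldots,\gamma_r\cdot z)\mid z\in\C^m\},
\]
with $T\asymp w_1/n_0$, with $D_j\asymp w_1/w_j$ for $j\le m$, and with $D_l\asymp L\log K$ for $l>m$.

The subgroup $\mathbf G'$ is the product of a subspace $W_0\subset\C^m$ and a subtorus. The characters trivial on this subtorus span a subspace $V\subset\Q\Gamma$, say of dimension $r'$. Then $W\cap\operatorname{Lie}\mathbf G'$ is identified with $W_1=W_0\cap V^\perp$, and $W_1\ne\C^m$. Extend a set of coordinates attaining $\kappa(V)$ to a coordinate system $J\neq\emptyset$ on $W_1^\perp\supset V$. The complement of $J$ is a coordinate system on $W_1$, and extends to one on $W_0$. Hence
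\[
T^{|J|}\ll(L\log K)^{r'}\prod_{j\in J}D_j,\qquad\text{that is,}\qquad\prod_{j\in J}K^{\kappa_j-2\eta}\ll(L\log K)^{r'}.
\]
But $\sum_{j\in J}\kappa_j>r'/2$, by (\ref{stable}) if $V\neq0$ and trivially if $V=0$. For large $K$ this contradicts (\ref{eta}).
\end{proof}

Besides $t$, we use a variable $u_{j,n}$ for each pair with $n_0<n<w_j$ and $a_{j,n}\ne0$, and variables $X_1,\ldots,X_g$. By (\ref{sparse}) and Lemma \ref{approx}, the total number $s$ of variables satisfies
\begin{equation}\label{dimension}
11K\le s\ll K,\qquad s-g\ll K^{1-\eta}.
\end{equation}
Put $Z_j=t_j+\sum_nu_{j,n}$. \emph{Monomials will always be taken in the coordinates $(t,u,X)$, and derivatives in the coordinates $(Z,u,X)$.} Define points $x$ and $p_c$, for $c=(c_1,\ldots,c_m)\in\Gamma$, by
\begin{align*}
x&:\quad t_j=\sum_{n\le n_0}a_{j,n}\beta^{-n},\quad u_{j,n}=a_{j,n}\beta^{-n},\quad X_i=y_i;\\
p_c&:\quad t_j=c_j,\quad u_{j,n}=0,\quad X_i=c_1\ \ (i\in I),\quad X_i=0\ \ (i\notin I).
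\end{align*}
We write an exponent vector as $f=(k,e)$, where $k$ belongs to $t$ or $Z$, and $e=((e_{j,n}),(e_i))$ belongs to $(u,X)$. Put
\begin{gather*}
\mu(e)=\sum ne_{j,n}+\sum b_ie_i,\qquad\mu'(e)=\sum ne_{j,n}+\sum b_{i-1}e_i,\\
\omega(f)=w\cdot k+\mu(e),\qquad\omega^*(f)=\omega(f)+(\ee^\delta-1)\sum_{i\in I}b_ie_i .
\end{gather*}
Finally let $H$ be a real number, sufficiently large in terms of $K$ and $N$, and put
\[
U=H/K,\qquad H_c=H\exp\Big(-\frac{\|c\|^2}{KL^2}\Big),\qquad\cR=\{(c,f)\mid c\in S,\ \omega(f)<H_c\}.
\]
For $c\in S$ we have $0\le H-H_c\le U(\log K)^2$. From here on, $o(\cdot)$ refers to $H\to\infty$ with $K$ and $N$ fixed.

Let $\bN$ be the matrix whose columns are indexed by the monomials $P$, and whose entry in row $(c,f)$ is $\partial^fP(p_c)$, for $c\in S^+$ and all $f$. We write $\bN[R,C]$ for the submatrix with rows $R$ and columns $C$, and likewise for other matrices.

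\begin{lemma}\label{basis}
There is a function $\psi:\Z_{\ge0}^m\to[0,\infty)$, nondecreasing in each coordinate, with the following properties.
\begin{itemize}
\item[\rm(i)] There is a bijection $k\mapsto(c,k')$ from $\Z_{\ge0}^m$ to $S\times\Z_{\ge0}^m$ such that $\psi(k)=H-H_c+w\cdot k'$.
\item[\rm(ii)] $\psi(k+k')\ge\psi(k)+n_0|k'|-mw_1$ for all $k,k'$.
\item[\rm(iii)] If $\Delta=\{(k,e)\mid\psi(k)+\mu(e)<H\}$, then $\bN[\cR,\Delta]$ is square and invertible.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathfrak a_h$ be the ideal of those $P\in F'[t]$ with $\partial^kP(c)=0$ whenever $c\in S$ and $H-H_c+w\cdot k<h$. Its codimension is the number of such pairs $(c,k)$. Fix a monomial order that refines the total degree. Let $\psi(k)$ be the largest $h$ for which $t^k$ is the leading monomial of an element of $\mathfrak a_h$. Then $\Card\{k\mid\psi(k)<h\}$ is the codimension of $\mathfrak a_h$ for every $h$, which gives (i). Monotonicity is clear. Since $Q_j\mathfrak a_h\subset\mathfrak a_{h+w_1}$, adding $E$ to a coordinate of $k$ increases $\psi$ by at least $w_1\ge n_0E$. This gives (ii).

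By (i), the matrix in (iii) is square. Suppose that a nonzero polynomial supported on $\Delta$ is killed by all the rows. Choose an $X$-monomial of maximal degree in it, with coefficient $P(t,u)$. Let $t^k$ be the largest $t$-monomial in $P$, and choose a $u$-monomial that occurs with it. Together these give some $(k,e)\in\Delta$. After the substitution $t_j=Z_j-\sum_nu_{j,n}$, the coefficient of the chosen $u$-monomial in $P$ is a polynomial in $Z$ with leading monomial $Z^k$. The rows with second component $e$ say that this polynomial lies in $\mathfrak a_{H-\mu(e)}$. Thus $\psi(k)\ge H-\mu(e)$, a contradiction.
\end{proof}

\subsection{Upper bounds for the minors}
Put $\Psi(f)=\psi(k)+\mu(e)$ and $\Phi(f)=\psi(k)+\mu'(e)\le\Psi(f)$, and
\[
\Delta(\tau)=\{f\mid\Psi(f)<H+\tau\},\qquad\Omega(\tau)=\{f\mid\Phi(f)<H+\tau\},\qquad\Omega=\Omega(U).
\]
Thus $\Delta=\Delta(0)$. These sets of monomials are closed under taking divisors, and the monomials in $\Omega$ have degree at most $H$. For $\epsilon=\pm1$, let $\bT_\epsilon$ be the matrix of $P\mapsto P(\,\cdot+\epsilon x)$ on the span of $\Omega$. Put
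\[
\bT=\begin{pmatrix}\bT_+\\ \bT_-\end{pmatrix},\qquad\bM=\begin{pmatrix}\bN[\cR,\Omega]\,\bT_+\\ \bN[\cR,\Omega]\,\bT_-\end{pmatrix}.
\]
The row $(\epsilon,c,f)$ of $\bM$ is the functional $P\mapsto\partial^fP(p_c+\epsilon x)$.

Let $\Sigma$ be a finite set of places of $F'$, independent of $K$ and containing the infinite places, outside which $\beta$ is a unit and all $a_{j,n}$ and all elements of $\Gamma$ are integral. If $|\beta|_v>1$, then $v$ lies above $v_0$. So there is a conjugate $\alpha\in\Gamma$ of $\bxi$ with $|\alpha_j-y|_v=|\xi_j-y|$ for all $j$ and all $y\in F$. We call it the conjugate attached to $v$.

Give the $l$th variable the radius $\Lambda_l=N^{C_1}$ if it is one of the $X_i$, and $\Lambda_l=K^{C_1}$ otherwise. The representations are tempered, so by Lemma \ref{approx} we can choose the constant $C_1$ such that the following holds for all $v\in\Sigma$.
\begin{itemize}
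\item[(a)] For $c\in S^+$, the $l$th coordinate of $p_c$ has absolute value at most $K^{-3}\Lambda_l$.
\item[(b)] If $|\beta|_v\le1$, the $l$th $(t,u,X)$-coordinate of $x$ has absolute value at most $K^{-3}\Lambda_l|\beta|_v^{-a}$, where $a=n_0,n,b_i$ for $t_j,u_{j,n},X_i$, respectively.
\item[(c)] If $|\beta|_v>1$ and $\alpha$ is attached to $v$, the $l$th $(Z,u,X)$-coordinate of $x-p_\alpha$ has absolute value at most $K^{-3}\Lambda_l|\beta|_v^{-\omega_l^*}$, where $\omega^*_l$ is the $l$th coefficient of $\omega^*$.
\end{itemize}
Put $\ell(f)=\sum_lf_l\log\Lambda_l$. If $R$ is a set of row or column indices, $\ell(R)$ denotes the sum of $\ell$ over their exponent vectors. We use the same notation for other functions.

Next we count. Let $\Pi$ be the product of the coefficients of $\omega$. Uniformly for $0\le h\le2H$, the simplex $\omega(f)<h$ contains $h^s/(s!\,\Pi)+o(H^s)$ lattice points. The sum over these points of $h-\omega(f)$, or of any single term $\omega_lf_l$, is $h^{s+1}/((s+1)!\,\Pi)+o(H^{s+1})$. Put
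\[
M=|\cR|=|\Delta|,\qquad\cV=\sum_{c\in S}\frac{H_c^{s+1}}{(s+1)!\,\Pi}\asymp MU,\qquad\cE=\cV K^{-1-\eta}.
\]
Lemma \ref{basis}(i) identifies $\Delta(\tau)$ and $\Omega(\tau)$ with disjoint unions of simplices of sizes $H_c+\tau$, where $c\in S$. Replacing $\mu$ by $\mu'$ halves $\Pi$, because $b_g=2b_0$. Therefore
\begin{gather}
|\Omega|\ll M,\qquad|\Omega(0)|=2M+o(M),\qquad\sum_{\Delta}(H-\Psi)=\cV+o(\cV),\label{count1}\\
\sum_{\Omega(0)}(H-\Phi)=2\cV+o(\cV),\qquad\sum_{\Omega(0)}(\Psi-\Phi)=2\cV\sum_i(\ee^{\delta_i}-1)+o(\cV).\label{count2}
\end{gather}
In the same way $\sum_\Omega\psi(k)\ll\cV(\log K)^2$ and $\sum_\cR w\cdot k\ll\cV$. By Lemma \ref{basis}(ii),
\begin{equation}\label{tdegree}
\sum_\Omega|k|\log K\ll\cE,\qquad\sum_\cR|k|\log K\ll\cE .
\end{equation}
Since $\sum_i(1/b_{i-1}-1/b_i)=1/(2N)$ and $\cV(\log N)/N\ll\cE$, we also get
\begin{equation}\label{ell}
\ell(\Delta)=\ell(\cR)+O(\cE),\qquad\ell(\Omega(0))=2\ell(\cR)+O(\cE).
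\end{equation}
Every expansion of a determinant below has $\exp(o(\cV))$ terms. The number of terms is thus absorbed by an error $O(\cE)$ in the logarithm.

\begin{lemma}\label{minors}
Let $v\in\Sigma$ and $C\subset\Omega$. For every set $R$ of $|C|$ rows of $\bN$,
\begin{equation}\label{Nbound}
\log|\det\bN[R,C]|_v\le\ell(C)-\ell(R)+O(\cE).
\end{equation}
If $|\beta|_v\le1$ and $\chi_v=\ell-\Psi\log|\beta|_v$, then for every set $R$ of $|C|$ rows of $\bT$,
\begin{equation}\label{Tbound}
\log|\det\bT[R,C]|_v\le\chi_v(C)-\chi_v(R)+O(\cE).
\end{equation}
\end{lemma}
\begin{proof}
Apply Cauchy's inequality, or the Gauss norm when $v$ is finite, on the $(Z,u,X)$-polydisc with centre $p_c$ and radii $\Lambda_l$. There $|t_j|_v\le(s+2)K^{C_1}$. By (a), the entry of $\bN$ in row $(c,f)$ and column $f'=(k',e')$ is at most
\[
(s+2)^{|k'|}(1+K^{-3})^H\exp(\ell(f')-\ell(f)).
\]
The entry of $\bT_\epsilon$ in row $f$ and column $f'\ge f$ is $\binom{f'}f(\epsilon x)^{f'-f}$, and its other entries are zero. We have $\binom{f'}fK^{-3|f'-f|}\le(1+K^{-3})^H$. By (b) and Lemma \ref{basis}(ii), this entry is at most
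\[
|\beta|_v^{-mw_1}(1+K^{-3})^H\exp(\chi_v(f')-\chi_v(f)).
\]
Both bounds now follow from (\ref{tdegree}) and $MHK^{-3}\ll\cE$.
\end{proof}

\subsection{The rank of the interpolation matrix}
At the place $v_1$ we compare $\bM$ with an interpolation problem at two points, which can be solved exactly.

\begin{lemma}\label{twopoints}
Let $h\in\R$. Consider the polynomials $P(X)$ spanned by the $X^e$ with $\sum b_{i-1}e_i<h$. Send $P$ to the coefficients of $X^e$ in $P(X+y)$ with $\sum b_ie_i<h$, together with those in $P(X-y)$ with $\sum b_ie_i<h-N$. The matrix of this map is square. As a polynomial in $y=(y_1,\ldots,y_g)$, its determinant is $A\prod y_i^{\sigma_i}$, where $A$ is a nonzero integer and $\sigma_i\ge0$ is the sum of $e_i$ over the columns minus its sum over the rows.
\end{lemma}
\begin{proof}
By homogeneity in each variable, it is enough to show that the map is bijective for $y=(1,\ldots,1)$. Put $Y_i=X_{i+1}-X_i$, of weight $b_i$, for $1\le i<g$. For a monomial $Y^a$ put $h_a=h-\sum b_ia_i$. The change of variables from $X$ to $(X_1,Y)$ and its inverse do not raise the weighted degree on the source. So the source has the basis $X_1^nY^a$ with $nN<h_a$.

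Similarly, the change from $(X_i\mp1)_i$, with weights $b_i$, to $(X_g\mp1,Y)$ preserves the weighted order of vanishing. Write $P=\sum P_a(X_g)Y^a$. Since $b_g=2N$, the image of $P$ is zero exactly when, for each $a$ with $h_a>0$, the polynomial $P_a$ is divisible by
\[
(X_g-1)^{\lceil h_a/(2N)\rceil}(X_g+1)^{\lceil(h_a-N)/(2N)\rceil}.
\]
This product has degree $\lceil h_a/N\rceil$, so the matrix is square. Given $P\ne0$ in the source, take a term $X_1^nY^a$ of $P$ with $n$ maximal. As $X_1=X_g-\sum Y_i$, the polynomial $P_a$ is nonzero of degree $n<\lceil h_a/N\rceil$. So the image of $P$ is not zero.
\end{proof}

\begin{lemma}\label{rank}
For $-H\le\tau\le U$ and $\tau\ne0$, the columns of $\bM$ indexed by $\Omega(\tau)$ have rank at least $|\Omega(\min\{\tau,0\})|-O(\cE/|\tau|)$.
\end{lemma}
\begin{proof}
We may assume $|\tau|\ge2N$, since otherwise the claim is trivial for large $H$. Write $\chi=\chi_{v_1}$ and $h_1=-\log|\beta|_{v_1}>0$. Put $\Delta_+=\Delta(\tau)$, $\Delta_-=\Delta(\tau-N)$ and
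\[
R_\tau=\{(\epsilon,f)\mid f\in\Delta_\epsilon\},\qquad\bT_0=\bT[R_\tau,\Omega(\tau)].
\]
The matrix $\bT_0$ is block triangular with respect to the exponents of $(t,u)$, and its diagonal blocks are those of Lemma \ref{twopoints}. So it is square, and $\det\bT_0=A\prod y_i^{\sigma_i}$ with a nonzero integer $A$. Here $\sum b_i\sigma_i=\Psi(\Omega(\tau))-\Psi(R_\tau)$, and the count that gave (\ref{ell}) shows $\sum\sigma_i\ll\cV/N$. Hence $\ell(\Omega(\tau))-\ell(R_\tau)\ll\cE$. The bound for binomial coefficients in the proof of Lemma \ref{minors} then gives $\log|A|\ll\cE$, and thus $\log|A|_{v_1}\ge-O(\cE)$. By Lemma \ref{approx}(iii),
\begin{equation}\label{model}
\log|\det\bT_0|_{v_1}\ge\chi(\Omega(\tau))-\chi(R_\tau)-O(\cE).
\end{equation}

Put $\bP=\bN[\cR,\Delta]^{-1}\bN[\cR,\Omega]$. Its rows are indexed by $\Delta$, and $\bP[\Delta,\Delta]$ is the identity. The number $\det\bN[\cR,\Delta]$ is nonzero and integral outside $\Sigma$. By (\ref{ell}), (\ref{Nbound}) and the product formula, its absolute value at $v_1$ is at least $\exp(-O(\cE))$. If $\det\bP[R,C]\neq0$, then $C\cap\Delta\subset R$, and this minor equals $\pm\det\bN[\cR,(\Delta\setminus R)\cup C]/\det\bN[\cR,\Delta]$. Therefore
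\begin{equation}\label{Pbound}
\begin{split}
\log|\det\bP[R,C]|_{v_1}&\le\ell(C)-\ell(R)+O(\cE)\\
&=\chi(C)-\chi(R)-h_1(\Psi(C)-\Psi(R))+O(\cE).
\end{split}
\end{equation}
Moreover $\Psi(C)\ge\Psi(R)$, since $\Psi<H$ on $\Delta$ and $\Psi\ge H$ off $\Delta$.

Define a square matrix $\bQ$ with rows $R_\tau$ and columns $\Omega(\tau)$. If $f\in\Delta$, its row $(\epsilon,f)$ is row $f$ of $\bP\bT_\epsilon$; call this a row of the first kind. If $f\notin\Delta$, it is row $f$ of $\bT_\epsilon$. There are at least $|\Omega(\min\{\tau,0\})|$ rows of the first kind, and they are linear combinations of the rows of $\bM$. So it suffices to prove that the corank $d$ of $\bQ$ is $O(\cE/|\tau|)$.

In each row $(\epsilon,f)$ of the first kind, take the contribution of the columns of $\bP$ outside $\Delta_\epsilon$. Let $\bE$ be the matrix of these contributions, with zeros in the other rows. Then $\bQ-\bE$ arises from $\bT_0$ by adding multiples of the other rows to rows of the first kind, so $\det(\bQ-\bE)=\det\bT_0$. A nonzero entry of $\bP$ used in $\bE$ has its row in $\Delta\cap\Delta_\epsilon$ and its column outside $\Delta\cup\Delta_\epsilon$. The value of $\Psi$ on the column thus exceeds its value on the row by at least $|\tau|/2$. By (\ref{Tbound}), (\ref{Pbound}) and the Cauchy--Binet formula,
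\begin{align*}
\log|\det\bQ[R,C]|_{v_1}&\le\chi(C)-\chi(R)+O(\cE),\\
\log|\det\bE[R,C]|_{v_1}&\le\chi(C)-\chi(R)-\tfrac12h_1|\tau||R|+O(\cE).
\end{align*}
Expand $\det(\bQ-\bE)$ as a signed sum of products of a minor of $\bQ$ and the complementary minor of $\bE$. In a nonzero product the minor of $\bE$ has size at least $d$. Comparison with (\ref{model}) gives $d|\tau|\ll\cE$.
\end{proof}

Go through the columns of $\bM$ in order of increasing $\Phi$, and keep each one that is independent of the preceding ones. Let $\cC\subset\Omega$ be the set obtained. Choose a set $\cR'$ of rows of $\bM$ such that
\[
\mathcal D=\det\bM[\cR',\cC]\ne0 .
\]

\begin{lemma}\label{columns}
We have
\begin{gather*}
0\le2M-|\cC|\ll MK^{-1-\eta},\qquad|\cC\,\triangle\,\Omega(0)|\ll MK^{-(1+\eta)/2},\\
\sum_{\cC}(H-\Phi)\ge2\cV-O(\cE\log K).
\end{gather*}
\end{lemma}
\begin{proof}
The rank in Lemma \ref{rank} equals $|\cC\cap\Omega(\tau)|$. Taking $\tau=U$ gives the first assertion. For the second take $\tau=-UK^{-(1+\eta)/2}$, and use $|\Omega(0)\setminus\Omega(\tau)|\ll M|\tau|/U$ and $|\cC|\le|\Omega(0)|+o(M)$. Finally, integration over $\tau$ gives
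\[
\sum_\cC(H+U-\Phi)\ge\sum_{\Omega(0)}(H+U-\Phi)-O\Big(\int_{-H}^U\min\{M,\cE/|\tau|\}\,d\tau\Big).
\]
The integral is $O(\cE\log K)$. The third assertion follows from (\ref{count2}) and the same bound for $|\cC|$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{key}}
We estimate $\mathcal D$ at every place. Outside $\Sigma$ it is integral.

Let $v\in\Sigma$ and $|\beta|_v\le1$. Expand $\mathcal D$ by the Cauchy--Binet formula. Each term involves two sets $C_+,C_-\subset\Omega$ of intermediate monomials with $|C_+|+|C_-|=|\cC|$. The set $\Delta$ maximizes the sum of $H-\Psi$, so
\[
\Psi(\cC)-\Psi(C_+)-\Psi(C_-)\le\mathsf A:=\sum_\cC(\Psi-H)+2\sum_\Delta(H-\Psi).
\]
By Lemma \ref{minors},
\begin{equation}\label{Aplace}
\log|\mathcal D|_v\le-\mathsf A\log|\beta|_v+\ell(\cC)-\ell(\cR')+O(\cE).
\end{equation}

Let $|\beta|_v>1$, let $\alpha$ be attached to $v$, and let $z$ be the vector of $(Z,u,X)$-coordinates of $x-p_\alpha$. Taylor's formula gives
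\[
\partial^fP(p_c+\epsilon x)=\sum_{f'\ge f,\ |f'|\le H}\binom{f'}f(\epsilon z)^{f'-f}\,\partial^{f'}P(p_{c+\epsilon\alpha}).
\]
Expand all the rows of $\mathcal D$ in this way. In a nonzero term, the rows $(c+\epsilon\alpha,f')$ of $\bN$ are distinct. Put
\[
\rho=\frac{\log2+G\delta}{s+1}\ll\frac1K.
\]
Add and subtract $\ee^\rho H_{c+\epsilon\alpha}$ in each row. By distinctness, the sum of $\omega^*(f')-\omega^*(f)$ over the rows is at least
\[
\mathsf B_\alpha:=\sum_{(\epsilon,c,f)\in\cR'}\big(\ee^\rho H_{c+\epsilon\alpha}-\omega^*(f)\big)-\sum_{c\in\Gamma}\sum_{f}\max\{\ee^\rho H_c-\omega^*(f),0\}.
\]
By (c), (\ref{Nbound}) and the same bound for binomial coefficients as before,
\begin{equation}\label{Bplace}
\log|\mathcal D|_v\le-\mathsf B_\alpha\log|\beta|_v+\ell(\cC)-\ell(\cR')+O(\cE).
\end{equation}

Let $C_2$ be the quotient of $\sum_{v\in\Sigma}d_v$ by the logarithmic height of $\beta$. The product formula, with (\ref{Aplace}) and (\ref{Bplace}), yields
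\begin{equation}\label{product}
\min_\alpha\mathsf B_\alpha\le\mathsf A+C_2(\ell(\cC)-\ell(\cR'))+O(\cE).
\end{equation}

\medskip
\emph{The right side of {\rm(\ref{product})}.} Put $\Xi(f)=\mu(e)-\mu'(e)+C_2\ell(0,e)$. By (\ref{count1}), (\ref{tdegree}) and Lemma \ref{columns},
\[
\mathsf A+C_2\ell(\cC)\le\Xi(\cC)+O(\cE\log K).
\]
The coefficients of the linear form $\Xi$ are nonnegative, and are $O(1/K)$ times those of $\mu'$. In particular $0\le\Xi\ll U$ on $\Omega$.

A uniformly distributed point of the standard $s$-dimensional simplex can be written as $(E_1,\ldots,E_s)/(E_0+\cdots+E_s)$, with independent exponential variables $E_l$. By Bernstein's inequality, a linear form with bounded coefficients is therefore within $O(K^{-1/2}\log K)$ of its mean, outside a set of probability $O(K^{-2})$. Now $\Omega$ is a union of simplices of sizes $H_c+U=H(1+O(K^{-1}(\log K)^2))$. Hence there is $\Xi_0\ge0$ such that
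\[
|\Xi(f)-\Xi_0|\ll UK^{-1/2}\log K
\]
for all but $O(MK^{-2})$ points $f\in\Omega$. Lemma \ref{columns} and $|\cC|\le|\Omega(0)|+o(M)$ give
\[
\Xi(\cC)\le\Xi(\Omega(0))+O(\cV K^{-1-\eta/2}\log K).
\]
By (\ref{count2}), (\ref{tdegree}) and (\ref{ell}), we have $\Xi(\Omega(0))=2\cV\sum(\ee^{\delta_i}-1)+2C_2\ell(\cR)+O(\cE)$. Also $2\ell(\cR)-\ell(\cR')\ll\cE$, because $\ell\ll U$ on $\cR$ and only $O(MK^{-1-\eta})$ rows of $\bM$ are omitted. So the right side of (\ref{product}) is at most
\begin{equation}\label{right}
2\cV\sum_i(\ee^{\delta_i}-1)+O(\cV K^{-1-\eta/3}).
\end{equation}

\medskip
\emph{The left side of {\rm(\ref{product})}.} We have $\sum_{c\notin S}H_c^{s+1}\ll K^{-2}H^{s+1}$, and the product of the coefficients of $\omega^*$ is $\ee^{G\delta}\Pi$. So the double sum in $\mathsf B_\alpha$ equals
\[
\ee^{(s+1)\rho-G\delta}\,\cV+O(\cE)=2\cV+O(\cE).
\]
Next we extend the first sum in $\mathsf B_\alpha$ to all the rows of $\bM$. A row contributes at most $O(U(\log K)^2)$ unless $H_c-\omega(f)>U\log K$. By (\ref{dimension}) there are $O(MK^{-11})$ rows of the latter type, and each contributes at most $2H$. So the extension increases the sum by at most $O(\cE(\log K)^2)$.

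The two signs now cancel the terms linear in $\alpha$:
\[
H_{c+\alpha}+H_{c-\alpha}\ge2\sqrt{H_{c+\alpha}H_{c-\alpha}}=2H_c\exp\Big(-\frac{\|\alpha\|^2}{KL^2}\Big).
\]
Moreover
\[
\sum_\cR H_c=(s+1)\cV+o(\cV),\qquad\sum_\cR\omega^*(f)=\big(s+G(\ee^\delta-1)\big)\cV+o(\cV).
\]
Since $\|\alpha\|\ll1$ and $\cV/L^2\le\cE$, we obtain
\begin{equation}\label{left}
\mathsf B_\alpha\ge2\cV\big((s+1)(\ee^\rho-1)-G(\ee^\delta-1)\big)-O(\cE(\log K)^2).
\end{equation}

\medskip
\emph{The contradiction.} Together, (\ref{product}), (\ref{right}) and (\ref{left}) show that
\begin{equation}\label{final}
\mathsf Y:=(s+1)(\ee^\rho-1)-G(\ee^\delta-1)-\sum_i(\ee^{\delta_i}-1)\le O(K^{-1-\eta/3}).
\end{equation}
We have $\sum\delta_i=\log2$, so $(s+1)\rho=G\delta+\sum\delta_i$ and the terms of first order in $\mathsf Y$ cancel. Using $\rho^2\ge2\rho\delta-\delta^2$ and then Lemma \ref{approx}(i), we get
\begin{align*}
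2\mathsf Y&=(s+1)\rho^2-G\delta^2-\sum_i\delta_i^2+O(K^{-2})\\
&\ge G\delta^2-\sum_i(\delta-\delta_i)^2-(s+1-g)\delta^2-O(K^{-2})\\
&\ge\Big(\frac{3G-1}4-(s+1-g)\Big)\delta^2-O(K^{-2}).
\end{align*}
Here $G\gg K/(\log K)^2$, while $s+1-g\ll K^{1-\eta}$ by (\ref{dimension}). Hence $\mathsf Y\gg K^{-1}(\log K)^{-2}$. For large $K$ this contradicts (\ref{final}). Theorem \ref{key} is proved, and with it Theorem \ref{main}. \qed

\end{document}
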